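\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, enumerate}
\newcommand{\real}{{\rm Re}\,}
\newcommand{\imag}{{\rm Im}\,}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Sl}{\mathcal S}
\newcommand{\dbar}{\overline\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the loss of smoothness of biholomorphic maps at finitely smooth, Levi degenerate boundaries. Between bounded pseudoconvex domains of class $\Cl^s$, $s\geq 2$, and of finite type $m$, measured by holomorphic discs, every biholomorphism has H\"older--Zygmund regularity $s-1+1/m$ up to the boundary. Between arbitrary bounded convex domains of class $\Cl^s$, $s>2$, it has regularity $s-1$. Both exponents are optimal. The first result is local, and it extends finite jet determination results for finitely smooth hypersurfaces to CR homeomorphisms.
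\end{abstract}

\title[A Kellogg--Warschawski theorem in several variables]{A Kellogg--Warschawski theorem for domains of finite type and for convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

By the theorem of O. Kellogg and S. Warschawski, a conformal map between plane domains of class $\Cl^s$, with $s>1$ not an integer, is of class $\Cl^s$ up to the boundary (see \cite{po}). In several variables and for $s=\infty$, the corresponding statement is due to C. Fefferman \cite{fe} for strictly pseudoconvex domains. Through the Bergman projection, it was extended to pseudoconvex domains of finite type \cite{be-li, ca1} and to convex domains \cite{bo-st}. For finite $s$, derivatives are lost. In the strictly pseudoconvex case this loss was studied by E. Ligocka \cite{li}, L. Lempert \cite{le1, le2}, S. Pinchuk and S. Khasanov \cite{pi-kh}, and Yu. Khurumov \cite{kh}, who found that it equals one half of a derivative; see \cite{su} for boundaries of class $\Cl^2$. The precise results rest on Levi nondegeneracy, which makes the conormal bundle totally real. For finitely smooth degenerate boundaries, the extension theorems we know of give continuity or H\"older continuity \cite{di-fo2, me, zi, bi}.

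Our starting point is that a weak form of Lempert's stationary discs survives any degeneracy. A transversal complex line cuts out a half-disc, whose conormal lift is holomorphic up to an error governed only by $s$. We pair this lift with the pull-back $Y$ of a constant vector field by the map, and obtain a scalar Riemann--Hilbert problem for the normal component of $Y$. The Levi form plays no role in that problem. The geometry enters afterwards: a holomorphic vector field with small normal component has integral curves that stay close to the boundary, and the type limits the size of such discs.

We say that a domain has {\it disc type at most $m$} if its holomorphic discs lying within distance $\delta$ of the boundary have derivative $O(\delta^{1/m})$ at the center (Definition \ref{deftype}). We denote by $\Lambda^\beta$ the H\"older--Zygmund class, which is $\Cl^\beta$ when $\beta$ is not an integer. Our main result is the following.

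\begin{theorem}\label{theo1}
Let $F:\Omega\to\Omega'$ be a biholomorphism between bounded domains in $\C^n$ with boundaries of class $\Cl^s$, where $s\geq 2$ is a real number.
\begin{enumerate}[i)]
\item If $\Omega$ and $\Omega'$ are pseudoconvex and of disc type at most $m$, then $F$ and $F^{-1}$ are of class $\Lambda^{s-1+1/m}$ up to the boundary.
\item If $\Omega$ and $\Omega'$ are convex and $s>2$, then $F$ and $F^{-1}$ are of class $\Lambda^{s-1}$ up to the boundary.
\end{enumerate}
For $n\geq 2$, the exponent in $i)$ is optimal for every $s$ and every even $m$, and the exponent in $ii)$ is optimal for every $s$.
\end{theorem}

Plane domains have $m=1$ and strictly pseudoconvex domains have $m=2$, so that $i)$ contains the exponents of Kellogg--Warschawski and of Khurumov. In $\C^2$, and for convex domains, one can take for $m$ the usual type as soon as $s\geq m$. In general, D'Angelo type at most $d$ gives $m\leq 4d^n$ when $s\geq 4d^n$ (Proposition \ref{proptype}). In $ii)$ there is no type condition, and the boundaries may contain holomorphic discs or Levi flat pieces.

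\vspace{0.5cm}

F. Bertrand and G. Della Sala \cite{be-de} introduced generalized stationary discs in order to prove finite jet determination on finitely smooth hypersurfaces of finite type in $\C^2$. Their result concerns CR maps which are assumed to have a certain number of derivatives. The local form of Theorem \ref{theo1} shows that these derivatives always exist. By a CR homeomorphism we mean a homeomorphism which is CR together with its inverse.

\begin{theorem}\label{theo2}
Let $M,M'\subset\C^n$ be pseudoconvex hypersurfaces of class $\Cl^s$, $s\geq 2$, whose pseudoconvex sides have disc type at most $m$ at $p\in M$ and $p'\in M'$. Then every germ of CR homeomorphism $(M,p)\to(M',p')$ is a diffeomorphism of class $\Lambda^{s-1+1/m}$.
\end{theorem}

The proofs use neither the $\dbar$-Neumann problem nor the Bergman projection. They do not reach branched proper maps or nonconvex domains of infinite type, and we do not settle the extension problem for arbitrary smoothly bounded domains.

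\vspace{0.5cm}

Section 2 contains the function spaces, the disc type, the half-discs and the Riemann--Hilbert problem. In Section 3 we establish the boundary condition satisfied by $Y$, without assuming that $F$ is differentiable at the boundary. Section 4 studies vector fields satisfying such a condition. The theorems and their consequences for jets are proved in Section 5.

\section{Preliminaries}

We write $\Delta$ for the unit disc and $\zeta=x+iy$ for its variable. For a domain $\Omega$ of class $\Cl^s$, $s\geq2$, we let $\delta$ be the distance to $b\Omega$ and $\rho$ the signed distance, negative in $\Omega$. Then $\rho$ is of class $\Cl^s$ near $b\Omega$. Objects attached to $\Omega'$ carry a prime. We put $\partial\rho\cdot v=\sum\rho_{z_j}v_j$ and
$$\varepsilon=\min(s-2,1/2)\geq 0 .$$
The symbols $\lesssim$ and $\approx$ denote inequalities up to constant factors. All estimates are understood near the boundary, or near the boundary point under consideration.

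\subsection{Spaces of functions}

Let $\beta\neq0$ be a real number. A function $u$, smooth in a Lipschitz domain, belongs to $\Sl^\beta$ if
$$|\nabla^ju|\leq C_j\delta^{\beta-j}\quad\mbox{for all integers } j\geq 0 \mbox{ with } j>\beta.$$
We use the following classical facts, which go back to Hardy, Littlewood and Zygmund (see \cite{kr}).
\begin{enumerate}[(S1)]
\item It suffices to check the estimate for all large $j$. If $u\in\Sl^\beta$, then $|\nabla^ju|\lesssim\delta^{\beta_--j}$ for all $j\geq0$, where $\beta_-=\min(\beta,0)$.
\item For $\beta>0$, the space $\Sl^\beta$ is an algebra contained in $\Lambda^\beta$, and it contains the holomorphic functions of $\Lambda^\beta$. Every function in $\Lambda^\beta$ agrees on the boundary with a function in $\Sl^\beta$.
\item If $u\in\Lambda^\beta$ and $v\in\Lambda^\alpha$ with $\beta>0$ and $\alpha>1$, then $u\circ v\in\Lambda^{\min(\alpha,\beta)}$.
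\end{enumerate}

We also need almost holomorphic extensions (see \cite{dy}). Fix $\chi_0\in\Cl_c^\infty(\R)$ equal to $1$ near $0$. For $u\in\Cl^\beta(\R)$ with compact support and $y>0$, set
$$\tilde u(\zeta)=\frac1{2\pi}\int e^{i\zeta\xi}\chi_0(y\xi)\hat u(\xi)\,d\xi .$$
Thus $\tilde u(\zeta)=\int u(x-yt)K(t)\,dt$ for a Schwartz function $K$, and $\tilde u$ is an extension of $u$ of class $\Cl^\beta$. It involves only frequencies $|\xi|\lesssim 1/y$, and $\dbar\tilde u$ involves only frequencies $|\xi|\approx1/y$. Hence
\begin{equation}\label{eqext}
\tilde u\in\Sl^\beta,\qquad |\nabla^j\dbar\tilde u|\lesssim y^{\beta-1-j}\quad\mbox{for all } j\geq0 .
\end{equation}

\subsection{Convex domains and pseudoconvex domains of finite type}

\begin{definition}\label{deftype}
The domain $\Omega$ has {\it disc type at most $m$} at $p\in b\Omega$ if there are a neighborhood $U$ of $p$ and a constant $C$ such that
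$$|g'(0)|\leq C\sup_\Delta(\delta\circ g)^{1/m}$$
for every holomorphic map $g:\Delta\to\Omega\cap U$. It has disc type at most $m$ if this holds at every boundary point.
\end{definition}

The condition follows from the familiar lower bound $|v|\delta^{-1/m}$ for the Kobayashi metric. Convex domains satisfy a substitute for it, in which the Euclidean norm is replaced by the seminorm
$$q_z(v)=|\partial\rho(z)\cdot v|+|\nabla(\partial\rho\cdot v)(z)|,\qquad v\in\C^n.$$
If $H$ denotes the real Hessian of $\rho$, the second term is comparable to $|Hv|+|H(iv)|$.

\begin{lemma}\label{lemconv}
Let $\Omega$ be bounded and convex, let $g:\Delta\to\Omega$ be holomorphic, and put $z=g(0)$, $v=g'(0)$. Then $|v|\lesssim1$, $|\partial\rho(z)\cdot v|\leq\delta(z)$, and $|\rho(z+\zeta v)|\leq2\delta(z)$ for $|\zeta|\leq1/2$. Moreover, $q_z(v)\lesssim\delta(z)^{\varepsilon/5}$.
\end{lemma}

\begin{proof}
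Averaging $g(re^{it})$ against the weight $1+\cos(t-t_0)$ shows that $z+\zeta v\in\Omega$ for $|\zeta|<1/2$. Since $\rho$ is convex, the first assertions follow. For $|\lambda|=1$, the function $t\mapsto\rho(z+t\lambda v)$ is $O(\delta(z))$ and is bounded in $\Cl^{2+\varepsilon}$. Its second derivative $\langle H\lambda v,\lambda v\rangle$ at $0$ is therefore $O(\delta(z)^{\varepsilon/(2+\varepsilon)})$. As $H$ is bounded and positive semidefinite, $|H\lambda v|^2\lesssim\langle H\lambda v,\lambda v\rangle$.
\end{proof}

For an integer $d\leq s$, we say that $b\Omega$ has type at most $d$ at $p$ if the Taylor polynomial of order $d$ of $\rho$ at $p$ has D'Angelo type at most $d$. The same is then true for its Taylor polynomials of higher order \cite{da}.

\begin{prop}\label{proptype}
Suppose that $b\Omega$ has type at most $d$ at $p$.
\begin{enumerate}[i)]
\item If $n=2$, or if $\Omega$ is bounded and convex, then $\Omega$ has disc type at most $d$ at $p$.
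\item If $s\geq4d^n$, then $\Omega$ has disc type at most $4d^n$ at $p$.
\end{enumerate}
\end{prop}

\begin{proof}
For unit vectors $v$ and $z$ near $p$, the nonconstant part of the Taylor polynomial of order $d$ of $\zeta\mapsto\rho(z+\zeta v)$ has norm bounded below. So $\sup_{|\zeta|\leq r}|\rho(z+\zeta v)|\gtrsim r^d$ for small $r$, and the convex case follows from Lemma \ref{lemconv}.

In the other cases, let $m$ be the claimed bound and suppose that it fails. There are then discs $g_j$ shrinking to $p$ with $\sup\delta\circ g_j=o(t_j^m)$, where $t_j=|g_j'(0)|\to0$. We may assume that $|g_j'|\leq2t_j$ on $\Delta$. Indeed, following Brody, let $\zeta_j$ maximize $(1/2-|\zeta|)|g_j'(\zeta)|$ and restrict $g_j$ to the disc of center $\zeta_j$ and radius $(1/2-|\zeta_j|)/2$. After rescaling, $t_j$ has decreased at most by a factor $4$.

Let $n=2$. In the usual polynomial coordinates \cite{ca2} centered at the boundary point closest to $g_j(0)$, we have, uniformly in $j$,
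$$\rho=\real z_2+P_j(z_1,\overline z_1)+o(|z_1|^d)+O(|z||z_2|).$$
Here $P_j$ is a polynomial of degree at most $d$, without harmonic terms, whose norm is bounded below. The norm $L_j$ of $P_j(t_j\,\cdot)$ satisfies $t_j^d\lesssim L_j\lesssim t_j^2$. Writing $g_j=(u_j,v_j)$, we get $|\real v_j|\lesssim L_j+t_j|v_j|$ and $v_j(0)=o(L_j)$. By Parseval's identity, $v_j/L_j$ is bounded in the Hardy space $H^2$. Along a subsequence, $v_j/L_j\to v$, $u_j/t_j\to u$ with $u$ nonconstant, and $P_j(t_j\,\cdot)/L_j\to P\neq0$. In the limit $\real v+P(u,\overline u)=0$. So $P$ is harmonic, a contradiction.

For $ii)$, put $\xi_j=g_j-g_j(0)$. As in \cite{da}, write the Taylor polynomial of order $m=4d^n$ of $\rho-\rho(g_j(0))$ at $g_j(0)$ in the form
$$P_j(\xi,\overline\xi)=2\real h_j(\xi)+|A_j(\xi)|^2-|B_j(\xi)|^2.$$
The maps $h_j,A_j,B_j$ are holomorphic polynomials vanishing at $0$, and they converge to the corresponding maps $h,A,B$ at $p$. We have $|P_j(\xi_j,\overline{\xi_j})|\leq\eta_j=o(t_j^m)$. By the two constants theorem, $|P_j(\xi_j(\zeta),\overline{\xi_j(\omega)})|\lesssim\eta_j^{1/2}$ for $\zeta,\omega$ in a fixed smaller disc $D$. Taking $\omega=0$ gives $|h_j\circ\xi_j|\lesssim\eta_j^{1/2}$ on $D$.

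Regard $A_j\circ\xi_j$ and $B_j\circ\xi_j$ as the kernels of operators $\mathsf A,\mathsf B:L^2(D)\to\C^N$. Then $\|\mathsf A^*\mathsf A-\mathsf B^*\mathsf B\|\lesssim\eta_j^{1/2}$, so the square roots differ by $O(\eta_j^{1/4})$. After adding $N$ zero components to $A_j$ and $B_j$, polar decomposition gives a unitary matrix $U_j$ such that $\Psi_j=(h_j,A_j-U_jB_j)$ satisfies $|\Psi_j\circ\xi_j|\lesssim\eta_j^{1/4}$ on $\frac12D$. We may assume that $U_j\to U$.

The ideal $(h,A-UB)$ has order of contact at most $d$ with holomorphic curves. By D'Angelo's inequality \cite{da}, its colength is then some $\mu\leq d^n$. The preparation theorem, with the coefficients of $\Psi_j$ as parameters, yields for large $j$ monic polynomials $W_{j,l}$ of degree $\mu$ such that $|W_{j,l}(\xi^l)|\lesssim|\Psi_j(\xi)|$ near $0$, for each coordinate $\xi^l$ of $\xi$. Some coordinate of $\xi_j$ maps $\frac12D$ over a disc of radius $\gtrsim t_j$. Hence $t_j^\mu\lesssim\eta_j^{1/4}=o(t_j^{d^n})$, a contradiction.
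\end{proof}

The next lemma is due to K. Diederich and J.E. Forn\ae ss \cite{di-fo1}. We recall the proof, which needs only two derivatives.

\begin{lemma}\label{lemdf}
Let $\Omega$ be pseudoconvex near $p\in b\Omega$ and let $0<\eta<1$. Near $p$ there is a plurisubharmonic function on $\Omega$ comparable to $-\delta^\eta$.
\end{lemma}

\begin{proof}
By Oka's lemma, the Levi form $L_\rho(v)$ at a point of $\Omega$ near $p$ is nonnegative if $\partial\rho\cdot v=0$. Thus $L_\rho(v)\geq-C|v||\partial\rho\cdot v|$ for all $v$. Put $u=-\log\delta+t|z-p|^2$ and $\lambda=|\partial\rho\cdot v|/\delta$. Then
$$L_u(v)-\eta|\partial u\cdot v|^2\geq\lambda^2-C\lambda|v|+t|v|^2-\eta\,(\lambda+t|z-p||v|)^2 .$$
This is nonnegative if we take first $t$ large and then $|z-p|$ small. So $-e^{-\eta u}$ is plurisubharmonic.
\end{proof}

\subsection{Almost stationary half-discs}\label{sechalf}

Let $p\in b\Omega$ and let $\nu\in\C^n$ satisfy $\partial\rho(p)\cdot\nu\neq0$. Choose affine coordinates $(z',z_n)$ centered at $p$, with the $z_n$-axis along $\C\nu$, in which
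$$\Omega=\{\imag z_n>\phi(z',\real z_n)\},\qquad\phi(0)=0,\quad d\phi(0)=0 .$$
For each small $z'$, we cut off in the variable $x$ and apply the extension (\ref{eqext}) twice. We first set
$$\psi(\zeta)=\zeta+i\tilde\phi(z',\zeta),\qquad f(\zeta)=(z',\psi(\zeta)),$$
and we then let $\sigma$ be the extension of $x\mapsto\partial\rho(f(x))$. We consider these maps on a small upper half-disc $D^+$ centered at $0$ and independent of $z'$.

The pair $(f,\sigma)$ is attached to the conormal bundle of $b\Omega$ along the diameter, and we call it an {\it almost stationary half-disc} in the direction $\nu$. The map $(z',\zeta)\mapsto f(\zeta)$ is a $\Cl^1$ diffeomorphism onto a one-sided neighborhood of $p$. Uniformly in $z'$, the functions $\psi$ and $\sigma$ satisfy (\ref{eqext}) with $\beta=s$ and $\beta=s-1$ respectively, and
$$\delta\circ f\approx y,\qquad|\partial\psi|\approx1,\qquad|\sigma-\partial\rho\circ f|\lesssim y .$$

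A holomorphic vector field $Y\in\Sl^\gamma$ is {\it admissible of order $\gamma$} if either $\gamma>-1$, or else $\gamma=-1$, $s>2$ and $\partial\rho\cdot Y$ is bounded. To such a field we associate on each half-disc the function
$$a=\sigma\cdot(Y\circ f).$$
It is integrable, uniformly in $z'$. From $\dbar a=\dbar\sigma\cdot(Y\circ f)+\dbar\psi\;\sigma\cdot(\partial_{z_n}Y)\circ f$ and (S1), we get
\begin{equation}\label{eqdbar}
|\nabla^j\dbar a|\lesssim y^{\mu-1-j}\quad\mbox{for all } j\geq0,\qquad\mu=s-1+\gamma_->0 .
\end{equation}
By Stokes' formula, $a$ has a distributional boundary value $a^*$ on the diameter. It is given by
\begin{equation}\label{eqbv}
\langle a^*,\chi|_\R\rangle=2i\int_{D^+}\dbar(\chi a)\,dx\,dy
\end{equation}
for $\chi$ of class $\Cl^1$ vanishing near the circular part of $bD^+$.

\begin{definition}
Let $\theta$ be a continuous real function on $b\Omega$ near $p$. An admissible field has {\it phase $\theta$} if, for every $\nu$ as above and on all the corresponding half-discs near $p$, the distribution $a^*$ is the product of $e^{i\theta\circ f}$ with a nonnegative measure.
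\end{definition}

\subsection{Regularity for a Riemann--Hilbert problem}

The following lemma is a form of the almost holomorphic reflection used in \cite{ni-we-ya, pi-kh}.

\begin{lemma}\label{lemrh}
Let $Y$ be admissible of order $\gamma$, with phase $\theta\in\Lambda^\beta$, $0<\beta\leq s-1$. Then $a\in\Sl^{\min(\mu,\beta)}$ on a smaller half-disc, uniformly in $z'$. In particular, $\partial\rho\cdot Y$ is bounded near $p$.
\end{lemma}

\begin{proof}
By (\ref{eqdbar}), the Cauchy transform of $\dbar a$ over $D^+$ is continuous on $\C$. Subtracting it from $a$ leaves an integrable holomorphic function whose boundary value is a measure. Locally, such a function differs from the Poisson integral of the measure by a function harmonic across the diameter. Hence $a(\cdot+iy)$ is locally bounded in $L^1$, and converges to $a^*$ weakly as a measure.

By Privalov's theorem there is a holomorphic function $b\in\Lambda^\beta$ with $\imag b=-\theta\circ f$ on an interval around $0$. The function $A=e^ba$ has a real boundary value there. Extend it by $A(\overline\zeta)=\overline{A(\zeta)}$. The boundary terms cancel, so the distribution $\dbar A$ is a function $g$ with $|\nabla^jg|\lesssim|y|^{\mu-1-j}$. Up to a holomorphic function with controlled $L^1$ norm, $A$ is the Cauchy transform of $g$.

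Let $k>\mu$. To estimate $\nabla^kA(\zeta)$, split $g$ by a cut-off function adapted to the disc of center $\zeta$ and radius $y/2$. The inner part contributes $O(y^{\mu-k})$, by scaling. The outer part contributes at most
$$C\int_{|\omega-\zeta|>y/4}|\imag\omega|^{\mu-1}|\omega-\zeta|^{-k-1}\lesssim y^{\mu-k}.$$
Thus $A\in\Sl^\mu$, and $a=e^{-b}A\in\Sl^{\min(\mu,\beta)}$ by (S2). The bounds involve only (\ref{eqdbar}), the $L^1$ norm of $a$ on $D^+$ and the norm of $\theta$. Finally, $a-(\partial\rho\cdot Y)\circ f=O(y|Y\circ f|)$ is bounded.
\end{proof}

\section{The boundary condition}

We work in one of the following two situations, each of which is symmetric in $F$ and $G=F^{-1}$.
\begin{enumerate}
\item[(FT)] The domains are pseudoconvex and of class $\Cl^s$, $s\geq2$, near $p$ and $p'$, and have disc type at most $m$ at these points. The map $F$ is a homeomorphism from a neighborhood of $p$ in $\overline\Omega$ onto a neighborhood of $p'=F(p)$ in $\overline{\Omega'}$, biholomorphic between the interior parts.
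\item[(CV)] The domains are bounded, convex and of class $\Cl^s$, $s>2$, the map $F:\Omega\to\Omega'$ is biholomorphic, and $p\in b\Omega$ is arbitrary.
\end{enumerate}
For $e\in\C^n$ we put
$$Y_e=(dF)^{-1}e=(dG\circ F)e,\qquad N=\partial\rho'\circ F .$$
Pulling back translations is a device familiar from the scaling method \cite{be-pi}. If $F$ were a $\Cl^1$ diffeomorphism of the closures, $\partial\rho\cdot Y_e$ would be a positive multiple of $N\cdot e$ on $b\Omega$. We show that this relation holds weakly.

\begin{theorem}\label{theophase}
In both situations $\delta'\circ F\approx\delta$, and $N$ is H\"older continuous up to the boundary near $p$. If $N(p)\cdot e\neq0$, then $Y_e$ is admissible and has phase $\arg(N\cdot e)$. In situation {\rm (FT)} it is admissible of some order $\gamma>-1$.
\end{theorem}

Once $N$ is known to be continuous and $Y_e$ admissible, the statement about the phase reduces to the following property, for all $e$ and all boundary points $p_1$ near $p$:
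\begin{equation}\label{eqsign}
\real(N(p_1)\cdot e)<0\quad\Longrightarrow\quad\real a^*\leq0\ \mbox{ near } p_1,\mbox{ on each half-disc.}
\end{equation}
Indeed, apply (\ref{eqsign}) to $\lambda e$, with $\lambda$ in a countable dense subset of $\C$. It shows that $a^*$ is a measure, and that its density $\omega$ with respect to $|a^*|$ satisfies $\real(\lambda\omega)\leq0$ almost everywhere on the set $\{\real(\lambda N\cdot e)<0\}$. This forces $\omega=N\cdot e/|N\cdot e|$.

Under the hypothesis of (\ref{eqsign}), the function $\delta'(F(z)+te)$ increases with $t$, for $z$ near $p_1$ and small $t\geq0$. Therefore
$$\Phi_t(z)=G(F(z)+te)$$
maps a fixed one-sided neighborhood of $p_1$ injectively into $\Omega$, and $\partial_t\Phi_t=Y_e$ at $t=0$. We write $Y=Y_e$.

\subsection{Proof in situation (FT)}

By Lemma \ref{lemdf} and the Hopf lemma, for every $\kappa>0$ we have near $p$
\begin{equation}\label{eqhopf}
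\delta^{1+\kappa}\lesssim\delta'\circ F\lesssim\delta^{1-\kappa}.
\end{equation}
We fix $\alpha=1/(2m)$ and $\kappa=\alpha/8$. Definition \ref{deftype}, applied to the discs $\zeta\mapsto G(w+\zeta\delta'(w)v/2)$ with $|v|=1$, gives
\begin{equation}\label{eqhol}
|dG|\lesssim\delta'^{\,\alpha-1}.
\end{equation}
So $G$, and likewise $F$ and $N$, belong to $\Lambda^\alpha$. Moreover $|Y|\lesssim\delta^{\alpha/2-1}$, so that $Y$ is admissible of order $\alpha/2-1$. In the same way,
\begin{equation}\label{eqdispl}
|\Phi_t-{\rm id}|\lesssim\min(t\,\delta^{\alpha/2-1},\,t^\alpha).
\end{equation}

We next estimate $J_t=\det d\Phi_t$. By the Cauchy estimates for $F$ and $G$ and by (\ref{eqhopf}), the pluriharmonic function $\log|\det dG|$ is $O(\log(1/\delta'))$. Its gradient is therefore $O(\delta'^{-1}\log(1/\delta'))$. Since $J_t=\det dG(F+te)/\det dG(F)$, it follows that
\begin{equation}\label{eqjac}
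|J_t-1|\lesssim t\,\delta^{-1-2\kappa}\quad\mbox{outside } E_t=\{\delta^{1+2\kappa}<t\}.
\end{equation}
By (\ref{eqhopf}), both $E_t$ and $\Phi_t(E_t)$ lie within distance $O(t^{1-4\kappa})$ of $b\Omega$. As $\Phi_t$ is injective, $\int_{E_t}(1+|J_t|^2)\lesssim t^{1-4\kappa}$. Together with (\ref{eqjac}), this gives
\begin{equation}\label{eqint}
\int|J_t-1|\lesssim t^{1-4\kappa},\qquad\int_{E_t}\delta\,|J_t-1|=o(t).
\end{equation}

Let $\chi$ be a smooth real function on $\C^n$ supported near $p_1$. Changing variables gives $\int(\chi\circ\Phi_t)^2|J_t|^2\leq\int_\Omega\chi^2$. By the Cauchy--Schwarz inequality, $\real\int_\Omega\chi\,(\chi\circ\Phi_t)J_t\leq\int_\Omega\chi^2$, that is,
\begin{equation}\label{eqthree}
\int_\Omega\chi\,(\chi\circ\Phi_t-\chi)+\real\int_\Omega\chi^2(J_t-1)+\real\int_\Omega\chi\,(\chi\circ\Phi_t-\chi)(J_t-1)\leq0 .
\end{equation}
We divide by $t$ and let $t\to0$. By (\ref{eqdispl}) and dominated convergence, the first term tends to $\real\int_\Omega Y(\chi^2)$. The third one is $O(t^{\alpha-4\kappa})$ by (\ref{eqdispl}) and (\ref{eqint}), so it tends to $0$.

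For the second term, take a coordinate with $\rho_{\overline z_n}\neq0$ and consider the bounded function $\chi_1=-\partial_{\overline z_n}(\chi^2/\rho_{\overline z_n})$. For $h$ holomorphic and $\tau>0$, integration by parts gives
$$\int_{\rho<-\tau}\chi^2h=\int_{\rho<-\tau}(\rho+\tau)\chi_1h .$$
As $\tau\to0$, this tends to $\int_\Omega\rho\chi_1h$ whenever $\delta h$ is integrable. We apply this to $h=J_t-1$ and to $h=\dv Y=\lim(J_t-1)/t$. By (\ref{eqjac}) and (\ref{eqint}),
$$\frac1t\int_\Omega\chi^2(J_t-1)=\int_\Omega\rho\chi_1\frac{J_t-1}t\ \longrightarrow\ \int_\Omega\rho\chi_1\,\dv Y=\lim_{\tau\to0}\int_{\rho<-\tau}\chi^2\,\dv Y .$$
Hence (\ref{eqthree}) and the divergence theorem yield
\begin{equation}\label{eqflux}
\lim_{\tau\to0}\ \real\int_{\rho=-\tau}\chi^2\,\partial\rho\cdot Y\,dS\leq0 .
\end{equation}

It remains to restrict (\ref{eqflux}) to the half-discs. In the coordinates of Subsection \ref{sechalf}, its left side is a positive multiple of the real part of
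$$\int_\Omega\partial_{\overline z_n}\Big(\frac{\chi^2\,\partial\rho\cdot Y}{\rho_{\overline z_n}}\Big)=\int I(z')\,dV(z'),$$
where $I(z')$ is the integral over the slice. The integrand is continuous in $\Omega$ and is $O(\delta^{\alpha/2-1})$, so $I$ is continuous. We may multiply $\chi$ by any smooth real function of $z'$, and we deduce that $\real I(z')\leq0$ for every $z'$. Apply Stokes' formula along the curves $f(\cdot+iy)$ and let $y\to0$. Since $y|Y\circ f|\to0$, we obtain
$$I(z')=\Big\langle a^*,\ (\chi\circ f)^2\,\frac{\partial_x\psi}{2i\,\rho_{\overline z_n}\circ f}\Big\rangle .$$
The last quotient is positive and of class $\Cl^1$ on the diameter. Squares of test functions are dense, for the $\Cl^1$ norm, among nonnegative test functions. This proves (\ref{eqsign}).

The phase is H\"older continuous, so $\partial\rho\cdot Y_e$ is bounded by Lemma \ref{lemrh}. Letting $e$ run through a basis, we see that $\rho\circ G$ has bounded gradient. Thus $\delta\circ G\lesssim\delta'$, and the reverse inequality follows by symmetry. \qed

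\subsection{Proof in situation (CV)}

Fix $0<c\leq\varepsilon/5$ such that $1/c$ is not an integer. The functions $\rho$ and $\rho'$ are convex, hence plurisubharmonic, and the Hopf lemma gives $\delta'\circ F\approx\delta$. Lemma \ref{lemconv}, applied to the discs $\zeta\mapsto G(w+\zeta\delta'(w)e/|e|)$, gives
\begin{equation}\label{eqstart}
|Y|\lesssim\delta^{-1},\qquad|\partial\rho\cdot Y|\lesssim1,\qquad q(Y)\lesssim\delta^{c-1}.
\end{equation}
So $Y$ is admissible of order $-1$. Exchanging the domains, we get $q'(dF\,e)\lesssim\delta^{c-1}$ for every $e$. Thus $|\nabla N|\lesssim\delta^{c-1}$ and $N\in\Lambda^c$, although we do not know yet that $F$ is continuous up to the boundary.

To prove (\ref{eqsign}) we use supporting hyperplanes, as Lempert does in \cite{le1}. The fields $Y_t=(\Phi_t-{\rm id})/t$ converge to $Y$. Each of them is bounded, and $|Y_t|\lesssim\delta^{-1}$ uniformly in $t$. Put $a_t=\sigma\cdot(Y_t\circ f)$. By convexity, $\real\sigma(x)\cdot(z-f(x))\leq0$ for all $z\in\Omega$. Hence $\real a_t\leq Cy/t$, and so $\real a_t^*\leq0$.

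In (\ref{eqbv}), choose the extension of a smooth test function so that $\dbar\chi=O(y)$. Since $|a_t|\lesssim y^{-1}$ and $|\dbar a_t|\lesssim y^{s-3}$ uniformly in $t$, dominated convergence gives $a_t^*\to a^*$. This proves (\ref{eqsign}). \qed

\section{Properties of vector fields with prescribed phase}

We write $q(\nabla^kY)$ and $|\partial\rho\cdot\nabla^kY|$ for the sums of the corresponding quantities over all partial derivatives of $Y$ of order $k$. We first show that the normal components of these derivatives are controlled by the phase.

\begin{prop}\label{propnormal}
Let $Y$ be admissible of order $\gamma$, with phase $\theta\in\Lambda^\beta$, $0<\beta\leq s-1$. Then for every large $k$ we have near $p$
\begin{equation}\label{eqnormal}
|\partial\rho\cdot\nabla^kY|\lesssim\delta^{\beta-k}+\delta^{\gamma+1+\varepsilon-k}+q(\nabla^{k-1}Y)+\delta\,q(\nabla^kY).
\end{equation}
In particular, $|\partial\rho\cdot\nabla^kY|\lesssim\delta^{\min(\beta,\gamma+1)-k}$.
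\end{prop}

\begin{proof}
The $k$-th powers of the vectors $\nu$ with $\partial\rho(p)\cdot\nu\neq0$ span the symmetric tensors of order $k$. It is therefore enough to estimate $\partial\rho\cdot\partial_{z_n}^kY$ in the coordinates of Subsection \ref{sechalf}. We have $\mu\geq\beta$ if $\gamma>0$, and $\mu\geq\gamma+1+\varepsilon$ if $\gamma<0$. So Lemma \ref{lemrh} gives
$$|\partial_\zeta^ka|\lesssim y^{\beta-k}+y^{\gamma+1+\varepsilon-k}.$$
On the other hand, since $Y$ is holomorphic,
$$\partial_\zeta^ka=\sum_{j=0}^kB_j\cdot(\partial_{z_n}^jY)\circ f,\qquad B_k=(\partial\psi)^k\sigma .$$
Each $B_j$ is a sum of products of one derivative of $\sigma$ and $j$ derivatives of $\partial\psi$, whose orders are nonnegative and add up to $k-j$. A factor of order $l$ is bounded if $l=0$. It is $O(y^{1-l})$ if $l\geq1$, it is $O(y^{1+\varepsilon-l})$ if $l\geq2$, and it is $O(y^{s-1-l})$ if $l>s-1$.

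If $\gamma<j\leq k-2$, then in each product either one factor has order at least $2$, or two factors have order at least $1$. So $|B_j|\lesssim y^{1+\varepsilon-k+j}$, and the $j$-th term is $O(y^{\gamma+1+\varepsilon-k})$.

If $j\leq\gamma$, then $|\partial_{z_n}^jY|\lesssim y^{-j}$. For large $k$, some factor in each product has order greater than $s-1$. So the $j$-th term is $O(y^{s-1-k})$, hence $O(y^{\beta-k})$.

For the two remaining terms we claim that, for $v\in\C^n$ and $q=q_{f(\zeta)}$,
\begin{equation}\label{eqsigma}
|\sigma\cdot v|+|\partial\sigma\cdot v|+y^{-1}|(\sigma-\partial\rho\circ f)\cdot v|\lesssim q(v)+y^\varepsilon|v| .
\end{equation}
This is clear if $\varepsilon=0$. If $\varepsilon>0$, both $\sigma$ and $\partial\rho\circ f$ are of class $\Cl^{1+\varepsilon}$. They agree on the diameter, where $\dbar\sigma=0$. The first derivatives of $\sigma\cdot v$ and of $(\partial\rho\circ f)\cdot v$ at $x$ are thus $O(q_{f(x)}(v))$. On the segment from $x$ to $\zeta$ they are $O(q(v)+y^\varepsilon|v|)$, and (\ref{eqsigma}) follows by integration.

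Now $B_{k-1}$ is a combination of $\sigma$ and $\partial\sigma$ with bounded coefficients. By (\ref{eqsigma}), the term $j=k-1$ is bounded by the right side of (\ref{eqnormal}). So is the error made by replacing $\sigma$ with $\partial\rho\circ f$ in the term $j=k$. Since $|\partial\psi|\approx1$, this proves (\ref{eqnormal}). The last assertion follows from $q(v)\lesssim|v|$.
\end{proof}

The tangential components are recovered from the discs obtained by integrating a derivative of $Y$ in complex time.

\begin{lemma}\label{lemflow}
Let $Z$ be a holomorphic vector field with $|\partial\rho\cdot Z|\lesssim\delta^{-l}$ and $|Z|\lesssim\delta^{-l'}$, where $l,l'>0$.
\begin{enumerate}[i)]
\item Suppose that $\Omega$ is bounded and that the estimates hold near all of $b\Omega$. Then there is $c_0>0$ such that every $z\in\Omega$ near $b\Omega$ is the center of a holomorphic disc in $\Omega$ with derivative $c_0\delta(z)^{l+1}Z(z)$ at $0$.
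\item Suppose that the estimates hold near $p$ and that $\Omega$ has disc type at most $m$ at $p$. Then $|Z|\lesssim\delta^{1/m-l-1}$ near $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta_0=\delta(z)$ and $R_0=c_0\delta_0^{l+1}$. Let $W=\Omega\cap\{\delta_0/2<\delta<2\delta_0\}$; in case $ii)$, intersect $W$ with a fixed small ball centered at $p$. Let $R\leq R_0$ be the largest radius such that the solution of $g'=Z(g)$, $g(0)=z$, exists on $\{|t|<R\}$ with values in $W$. On this disc,
$$|\rho(g(t))-\rho(z)|\leq C\delta_0^{-l}|t|\leq\delta_0/4$$
if $c_0$ is small. In case $ii)$, Definition \ref{deftype} applied to subdiscs gives moreover
$$|g'(t)|\lesssim\min\Big(\frac{\delta_0^{1/m}}{R-|t|},\ \delta_0^{-l'}\Big),\qquad\mbox{hence}\qquad|g(t)-z|\lesssim\delta_0^{1/m}\log\frac1{\delta_0}.$$
In both cases $g$ stays in a compact subset of $W$, so that it extends to a larger disc with values in $W$. Hence $R=R_0$. This proves $i)$, and $ii)$ follows from the bound on $g'(0)$.
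\end{proof}

\section{Boundary regularity and finite jet determination}

We first record how the regularity of the fields $Y_e$ passes to the map.

\begin{lemma}\label{lemtransfer}
In situation {\rm (FT)} or {\rm (CV)}, suppose that $(dF)^{-1}\in\Sl^\gamma$ with $\gamma>-1$, $\gamma\neq0$. Then $G\in\Lambda^{\gamma+1}$.
\end{lemma}

\begin{proof}
We have $dG=(dF)^{-1}\circ G$ and $\delta\circ G\approx\delta'$. If $\gamma<0$, then $|dG|\lesssim\delta'^{\,\gamma}$ and we are done. If $\gamma>0$, then $G$ is Lipschitz. So $dG$ is H\"older continuous, and $G\in\Lambda^\alpha$ for some $\alpha>1$. By (S3), $G\in\Lambda^{\min(\alpha,\gamma)+1}$, and we iterate.
\end{proof}

\subsection{Domains of finite type}

\begin{theorem}\label{theoloc}
In situation {\rm (FT)}, the maps $F$ and $G$ are of class $\Lambda^{s-1+1/m}$ near $p$ and $p'$.
\end{theorem}

\begin{proof}
Let $P(\gamma)$ be the statement that $(dF)^{-1}$ and $(dG)^{-1}$ belong to $\Sl^\gamma$ near $p$ and $p'$. By Theorem \ref{theophase}, it holds for some $\gamma>-1$. Assume $P(\gamma)$, with $\gamma\neq0$, and put $\beta=\min(\gamma+1,s-1)$.

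By Lemma \ref{lemtransfer}, $F\in\Lambda^{\gamma+1}$. Since $\partial\rho'$ is of class $\Cl^{s-1}$, we get $N\in\Lambda^\beta$. By Theorem \ref{theophase}, the fields $Y_e$ with $N(p)\cdot e\neq0$ have phases in $\Lambda^\beta$. For large $k$, Proposition \ref{propnormal} gives $|\partial\rho\cdot\nabla^kY_e|\lesssim\delta^{\beta-k}$. Lemma \ref{lemflow} $ii)$, applied to each derivative of order $k$, then gives
$$|\nabla^kY_e|\lesssim\delta^{\beta-1+1/m-k}.$$
Such vectors $e$ span $\C^n$, and the same argument applies to $G$. Therefore
$$P(\gamma)\ \Longrightarrow\ P\big(\min(\gamma,s-2)+1/m\big).$$
We decrease the initial exponent slightly, if necessary, so that the value $0$ never occurs. After finitely many steps we reach $P(s-2+1/m)$, and Lemma \ref{lemtransfer} concludes the proof.
\end{proof}

\begin{remark}
Pseudoconvexity was used only to obtain (\ref{eqhopf}). So Theorem \ref{theoloc} remains true without it if $F$ is bi-Lipschitz. The theorem also shows that two domains as in (FT) have the same disc types at $p$ and $p'$.
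\end{remark}

\begin{proof}[Proof of Theorem \ref{theo1} $i)$]
By \cite{di-fo1}, a bounded pseudoconvex domain of class $\Cl^2$ carries a plurisubharmonic function comparable to $-\delta^\eta$, for some $\eta>0$. The Hopf lemma then gives $\delta\circ G\lesssim\delta'^{\,\eta}$. Consider the discs $\zeta\mapsto G(w+r\zeta\delta'(w)v)$ with $|v|=1$ and $w$ near $b\Omega'$. By the Schwarz lemma, for a fixed small $r$ each of them lies in one of finitely many neighborhoods given by Definition \ref{deftype}. Hence $|dG|\lesssim\delta'^{\,\eta/m-1}$. So $G$, and likewise $F$, is H\"older continuous on the closure, and Theorem \ref{theoloc} applies at every boundary point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $F$ be the germ and $G$ its inverse, and let $\Omega,\Omega'$ be the pseudoconvex sides, with inner normals $\nu,\nu'$ at $p,p'$. We show that (FT) holds.

The hypersurface $M$ contains no nonconstant disc near $p$, since its translates by $t\nu$ would violate Definition \ref{deftype}. By Tr\'epreau's theorem \cite{tr}, the continuous CR functions on a given neighborhood of $p$ in $M$ extend holomorphically to a common one-sided neighborhood. For a small ball $B$ centered at $p$ and small $t>0$, the domains of holomorphy $\Omega_t=(\Omega\cap B)-t\nu$ contain a fixed neighborhood of $p$ in $M$, and have $p-t\nu$ on their boundary. So the side of extension is $\Omega$. The same holds for $M'$. Thus $F$ and $G$ extend holomorphically to $\Omega$ and $\Omega'$, continuously up to the hypersurfaces.

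Define $\Omega_t'$ in the same way, with a ball $B'$ such that $G$ is continuous on the closure of $\Omega'\cap B'$. For $h\in\mathcal O(\Omega_t')$, the CR function $h\circ F$ extends to a one-sided neighborhood of $p$ independent of $h$ and $t$. Evaluation of the extension at a point $z$ is a character of $\mathcal O(\Omega_t')$. It is therefore the evaluation at a point of $\Omega_t'$, which must be $F(z)$. So $G(F+t\nu')$ is well defined and holomorphic. Letting $t\to0$, we find that $F$ takes values in $\overline{\Omega'}$ and that $G\circ F$ is holomorphic. Being the identity on $M$, it is the identity. Hence $F$ is injective, thus open, and takes values in $\Omega'$. By symmetry (FT) holds, and Theorem \ref{theoloc} applies.
\end{proof}

\subsection{Convex domains}

Here the discs of Lemma \ref{lemflow} may be large, and the Euclidean norm gives no gain. The gain comes instead from the seminorm $q$, which controls both the error terms in (\ref{eqnormal}) and the derivatives of the phase. A semidefinite Hessian is used in a similar spirit by H. Boas and E. Straube \cite{bo-st}.

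\begin{proof}[Proof of Theorem \ref{theo1} $ii)$]
Let $c$ be as in (\ref{eqstart}). Let $Q(\gamma)$ be the statement that all the fields $Y=(dF)^{-1}e$ satisfy
$$|\nabla^kY|\lesssim\delta^{\gamma-k},\qquad q(\nabla^kY)\lesssim\delta^{\gamma+c-k}\qquad\mbox{for all large } k,$$
and that the same holds for the fields $Y'=(dG)^{-1}e$ on $\Omega'$. By (\ref{eqstart}), on the ball of center $z$ and radius $\delta(z)/2$ we have $q_z(Y)\leq q(Y)+C\delta^\varepsilon|Y|\lesssim\delta^{c-1}$. The Cauchy estimates for the fixed seminorm $q_z$ give $Q(-1)$.

Assume $Q(\gamma)$, where $-1\leq\gamma<s-2$, and put $\gamma_1=\min(\gamma+c,s-2)$. Suppose that $\gamma$ and $\gamma_1$ are not zero. By (S2), choose $\widetilde H\in\Sl^{s-2}$ on $\Omega'$ which agrees with the Hessian $H'$ of $\rho'$ on $b\Omega'$. Then $\widetilde H-H'=O(\delta'^{\,\varepsilon})$. We claim that
$$V=\widetilde HY'\in\Sl^{\gamma_1}.$$
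Indeed, expand $\nabla^kV$ by the Leibniz rule, with $k$ large. The term $\widetilde H\nabla^kY'$ is $O(\delta'^{\,\gamma+c-k})$ by $Q(\gamma)$. A term $\nabla^j\widetilde H\,\nabla^{k-j}Y'$ with $j\geq1$ is $O(\delta'^{\,\gamma+\varepsilon-k})$ if $k-j>\gamma$, and $O(\delta'^{\,s-2-k})$ otherwise.

The derivative of $(\nabla\rho')\circ F$ in the real direction $e$ is
$$(H'Y')\circ F=V\circ F+O(\delta^{\varepsilon+\gamma_-}).$$
If $\gamma_1<0$, it is $O(\delta^{\gamma_1})$, and so $N\in\Lambda^{\gamma_1+1}$. If $\gamma_1>0$, then $\gamma>-c$, the error term tends to $0$ at the boundary, and $F\in\Lambda^{\gamma+1}$ by Lemma \ref{lemtransfer}. Thus $N$ is of class $\Cl^1$ up to $b\Omega$, where its derivatives are given by the functions $V\circ F$. These belong to $\Lambda^{\gamma_1}$ if $\gamma>0$, by (S3). They belong to $\Lambda^{\gamma_1/2}$ if $\gamma<0$, since then $F\in\Lambda^{1/2}$. In all cases $N|_{b\Omega}\in\Lambda^\beta$, where
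$$\beta=\begin{cases}1+\gamma_1/2&\mbox{if }\gamma<0<\gamma_1,\\ 1+\gamma_1&\mbox{otherwise.}\end{cases}$$

Since $\beta\leq\gamma+1+c$, Theorem \ref{theophase}, estimate (\ref{eqnormal}) and $Q(\gamma)$ give
$$|\partial\rho\cdot\nabla^kY_e|\lesssim\delta^{\beta-k}$$
near every $p\in b\Omega$ with $N(p)\cdot e\neq0$. By linearity in $e$ and compactness, this holds for all $e$ near all of $b\Omega$. We apply Lemma \ref{lemflow} $i)$ to each derivative of order $k$, and Lemma \ref{lemconv} to the resulting discs. This gives
$$|\nabla^kY_e|\lesssim\delta^{\beta-1-k},\qquad q(\nabla^kY_e)\lesssim\delta^{\beta-1+c-k}.$$
By symmetry, $Q(\beta-1)$ holds.

Starting from $-1$, the exponent increases by $c$ until it lies in $(-c,0)$; it misses $0$ because $1/c$ is not an integer. The next step makes it positive. It then increases again by $c$ at each step, until it reaches $s-2$. So $Q(s-2)$ holds, and Lemma \ref{lemtransfer} shows that $F$ and $G$ belong to $\Lambda^{s-1}$.
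\end{proof}

\subsection{Optimality of the exponents}

We use a shear of a complex ellipsoid. For $m=2$, it is the usual kind of example exhibiting the loss of half a derivative.

\begin{prop}\label{propsharp}
Let $n\geq2$, let $m\geq2$ be even, and let $s>2$ not be an integer. There is a biholomorphism between bounded convex domains of class $\Cl^s$ and of disc type at most $m$ which belongs to no $\Lambda^{\beta'}$ with $\beta'>s-1+1/m$.
\end{prop}

\begin{proof}
Put $\beta=s-1+1/m$ and $h(z_n)=z_n^{\beta+i}$ for $\real z_n>0$. Then $|h^{(j)}|\approx|z_n|^{\beta-j}$ for every $j$. For small $\tau>0$, consider
$$\Omega=\{|z_1|^m+|z_2|^2+\dots+|z_n|^2<2\real z_n\},\qquad F(z)=(z_1+\tau h(z_n),z_2,\dots,z_n).$$
By (S2), $F$ is in no class $\Lambda^{\beta'}$ with $\beta'>\beta$. The image $\Omega'=F(\Omega)$ is defined by
$$r=|z_1-\tau h(z_n)|^m+|z_2|^2+\dots+|z_n|^2-2\real z_n<0 .$$
It lies in a convex set $K=\{|z_1|^m\leq C\,\real z_n,\ |z|\leq C\}$. Up to a polynomial, $r$ is a combination of monomials of degree $m$ in $z_1,\overline z_1,h,\overline h$, each containing $h$ or $\overline h$. On $K$, their derivatives of order $j$ are
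$$O(|z_n|^{(m-1)/m+\beta-j})=O(|z_n|^{s-j}).$$
Since $|z_n|$ is at least the distance to $bK$, (S2) shows that $r$ is of class $\Cl^s$ on $K$. So it has an extension of class $\Cl^s$ to $\C^n$. As $F$ is a $\Cl^1$ diffeomorphism of the closures, $dr\neq0$ on $b\Omega'$, and $b\Omega'$ is of class $\Cl^s$.

On $\Omega'$ we have $|z_1-\tau h|^m\leq2|z_n|$. The real Hessian of $r$ is therefore at least $(2-C\tau|z_n|^{s-2})|dz_n|^2$, and $\Omega'$ is convex for small $\tau$. Finally, $\Omega$ has disc type at most $m$ by Proposition \ref{proptype}. So has $\Omega'$, because $F$ is bi-Lipschitz.
\end{proof}

For an arbitrary $s\geq2$, we apply Proposition \ref{propsharp} with noninteger values decreasing to $s$. This shows that the exponent in Theorem \ref{theo1} $i)$ cannot be increased. Letting also $m\to\infty$ shows the same for $ii)$, and completes the proof of Theorem \ref{theo1}.

\subsection{Finite jet determination}

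Let $M\subset\C^2$ be a pseudoconvex hypersurface of class $\Cl^{d/2+k_0+5}$ of the form considered in \cite[(3.1)]{be-de}. Thus $M$ is given by
$$\real w=P(z,\overline z)+O\big(|z|^{d+1}+|\imag w||z|^{d-1}+|\imag w|^2\big),\qquad P=\sum_{j=d-k_0}^{k_0}\alpha_jz^j\overline z^{d-j},$$
where $d/2\leq k_0\leq d-1$, $\alpha_{k_0}\neq0$ and $P_{z\overline z}>0$ for $z\neq0$. Put $\ell=k_0-d/2+2$. By \cite[Theorem 5.4]{be-de}, germs of CR diffeomorphisms of $(M,0)$ of class $\Cl^\ell$ are determined by their $\ell$-jet at $0$. Proposition \ref{proptype} and Theorem \ref{theo2} remove the differentiability assumption.

\begin{cor}
Every germ of CR homeomorphism $(M,0)\to(M,0)$ is a diffeomorphism of class $\Cl^{d/2+k_0+4+1/d}$, and it is determined by its $\ell$-jet at $0$.
\end{cor}

In the global setting, C. Lou, J. Qiao, H. Wang and Y. Zhong \cite[Theorem 1.1]{lo} have proved that a holomorphic self-map $H$ of a bounded domain is the identity if $H(z)=z+o(|z-p|^3)$ at a Dini-smooth boundary point $p$. Applying this to $F_2^{-1}\circ F_1$, we obtain a boundary uniqueness theorem for finitely smooth domains in any dimension.

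\begin{cor}
Let $\Omega$ and $\Omega'$ be as in Theorem \ref{theo1} $i)$ with $s\geq4$, or as in Theorem \ref{theo1} $ii)$ with $s>4$. Then all biholomorphisms from $\Omega$ onto $\Omega'$ are of class $\Cl^3$ up to the boundary. If two of them, $F_1$ and $F_2$, have the same $3$-jet at one boundary point, then $F_1=F_2$.
\end{cor}

\end{document}
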